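\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\asym}{\mathbf{ASym}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\ii}{\mathrm i}

\title[The arctic boundary of ASMs]{The arctic boundary of alternating sign matrices: a Pfaffian for frozen corners and convergence to the Airy line ensemble}
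\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Descending plane partitions are families of non-intersecting lattice paths. The equinumerous alternating sign matrices (ASMs) are families of osculating paths, to which the usual determinantal methods do not apply. We prove that, near every point of the arctic curve other than the four points of tangency, the paths of a uniformly random ASM converge to the Airy line ensemble. In particular, the boundary of the frozen region converges to the Airy$_2$ process. The main enumerative ingredient is a Pfaffian formula for the number of ASMs with an arbitrary rectangular block of zeros in a corner. We derive it from the multivariate generating function of monotone triangles due to Fischer and Schreier-Aigner.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{alternating sign matrix} (ASM) of order $n$ is an $n\times n$ matrix in which the non-zero entries of every row and of every column read $1,-1,1,\ldots,-1,1$. The smallest one that is not a permutation matrix is
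\begin{equation}\label{small}
\begin{pmatrix}0&1&0\\1&-1&1\\0&1&0\end{pmatrix}.
\end{equation}
Zeilberger \cite{Zei96a}, and then Kuperberg \cite{Kup96}, proved that their number is
$$A_n=\prod_{i=0}^{n-1}\frac{(3i+1)!}{(n+i)!}.$$
By a theorem of Andrews \cite{And79}, the same product counts descending plane partitions (DPPs) with parts at most $n$. Much work has gone into explaining this coincidence, through equidistributed statistics \cite{BDZ13,FSA} and through bijective constructions \cite{FK}.

One reason to look for an explanation is that the two sides are not equally well understood. DPPs are families of non-intersecting lattice paths, and these can be studied with determinants. ASMs are also families of lattice paths, but their paths may touch at vertices, and the Lindstr\"om--Gessel--Viennot lemma does not apply. Questions about large random objects that are well understood for lozenge tilings have therefore been difficult for ASMs.

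\medskip

A prominent question of this kind concerns the \emph{frozen regions}. A large random ASM has a macroscopic region of zeros in each corner. Colomo and Pronko \cite{CP10} predicted, and Aggarwal \cite{Agg20} proved, that after division by $n$ the boundary of the top left region approaches the arc
\begin{equation}\label{arctic}
\rho(1-\rho)+\sigma(1-\sigma)+\rho\sigma=\tfrac14,\qquad 0\le \rho,\sigma\le\tfrac12 .
\end{equation}
The four arcs form the \emph{arctic curve}. The limit shape inside it is the subject of recent work of Bufetov and Obukhov \cite{BO26}. If each $-1$ is given the weight $2$, one obtains the determinantal model of domino tilings of the Aztec diamond, for which Johansson \cite{Joh05} showed that the fluctuations of the frozen boundary converge to the Airy$_2$ process. The same limit has been expected for uniformly random ASMs, see \cite{ACJ23,PS24}.

Three results in this direction are known to us. At the four points where the arctic curve touches the boundary of the square, Gorin \cite{Gor14} obtained the GUE corners process. Ayyer, Chhita and Johansson \cite{ACJ23} proved that the maximum of the top path has GOE Tracy--Widom fluctuations. Finally, Colomo and Pronko \cite{CP24} conjectured a determinant for the number of ASMs with a \emph{square} block of zeros in a corner, and showed that it leads to the GUE Tracy--Widom distribution at the point $\rho=\sigma$ of \eqref{arctic}. Their conjecture was reformulated by Fischer and Reibnegger \cite{FR26} and proved by Li \cite{Li26}. As far as we know, convergence to the Airy$_2$ process has not been proved at any point of the curve.

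\medskip

The purpose of this paper is to prove this convergence at every point of the arctic curve other than the four points of tangency. We prove it jointly for the frozen boundary and all the paths behind it, so that the limit is the full Airy line ensemble. Thus, at the edge of the frozen region, the osculating paths of an ASM have the same scaling limit as non-intersecting paths.

\section{Main definitions and main results}

For an ASM $(a_{i,j})$ of order $n$ and $0\le r,s\le n$, let
$$H(r,s)=\sum_{i\le r,\ j\le s}a_{i,j}.$$
The functions that arise in this way are exactly those that increase by $0$ or $1$ when $r$ or $s$ increases by $1$, and that satisfy $H(0,j)=H(j,0)=0$ and $H(n,j)=H(j,n)=j$.

\begin{definition}
The \emph{$k$-th level line} of the ASM is the function
$$\Lambda_k(\tau)=\max\{r+s:\ r-s=\tau,\ H(r,s)<k\},\qquad |\tau|\le n-k,$$
interpolated linearly between consecutive integers.
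\end{definition}

Since $H$ is monotone, $\Lambda_k$ has steps $\pm1$. The level lines are the osculating paths of the ASM in rotated coordinates. For \eqref{small}, the values of $\Lambda_1$ are $2,1,2,1,2$ and those of $\Lambda_2$ are $3,4,3$. The first level line bounds the frozen region: the top left $r\times s$ block of the ASM is zero if and only if $\Lambda_1(r-s)\ge r+s$.

Fix $\xi\in(0,1)$, and put $\eta=1-\xi$ and $d=\sqrt{1-\xi\eta}$. As $\xi$ varies,
\begin{equation}\label{rhosigma}
\rho=1-\frac{1+\xi}{2d},\qquad \sigma=1-\frac{1+\eta}{2d}
\end{equation}
runs through the arc \eqref{arctic} without its endpoints. We use the scales
$$\gamma=\frac{(3n\xi^2\eta^2)^{1/3}}{2d},\qquad \beta=\frac{2\gamma^2}{\xi\eta},$$
and measure the level lines from the tangent to the arctic curve at $(n\rho,n\sigma)$:
\begin{equation}\label{X}
X_k^n(t)=\frac{n(\rho+\sigma)+(\eta-\xi)\beta t-\Lambda_k\bigl(n(\rho-\sigma)+\beta t\bigr)}{2\gamma}.
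\end{equation}

The \emph{Airy line ensemble} \cite{PS02,CH14} is the stationary sequence $\cA_1>\cA_2>\cdots$ of random continuous functions on $\mathbb R$ whose finite-dimensional distributions are given by the extended Airy kernel. Its top curve is the Airy$_2$ process. Each $\cA_1(t)$ has the GUE Tracy--Widom distribution function
$$F_2(u)=\det(1-K_{\Ai})_{L^2(u,\infty)},\qquad K_{\Ai}(x,y)=\int_0^\infty\Ai(x+\lambda)\Ai(y+\lambda)\,d\lambda .$$
The first main result identifies the scaling limit of the level lines.

\begin{theorem}\label{main1}
Let $\xi\in(0,1)$, and choose an ASM of order $n$ uniformly at random. For all $k\ge1$ and $T>0$, as $n\to\infty$,
$$\bigl(X^n_1(t),\ldots,X^n_k(t)\bigr)\longrightarrow\bigl(\cA_1(t)-t^2,\ldots,\cA_k(t)-t^2\bigr)$$
in distribution in $C([-T,T],\mathbb R^k)$.
\end{theorem}

By symmetry, the same holds along the other three arcs.

\bigskip

The second main result is the exact formula behind this theorem. Let $P_n(r,s)$ be the proportion of ASMs of order $n$ whose top left $r\times s$ block is zero. By the refined ASM theorem \cite{Zei96b}, the generating function of ASMs with respect to the number of zeros preceding the $1$ in the top row is
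\begin{equation}\label{h}
h_n(z)=\frac{A_n}{\binom{3n-2}{n-1}}\sum_{j=0}^{n-1}\binom{n-1+j}{n-1}\binom{2n-2-j}{n-1}z^j .
\end{equation}
We set
$$p(z)=\frac{z\,h_n(z)}{A_n},\qquad q(z)=\frac{(1-z)h_{n+1}(z)}{A_n},\qquad D^{\pm}(x,y)=q(x)p(y)\pm p(x)q(y),$$
and, with $S(x,y)=1-x+xy$,
$$\kappa(x,y)=\frac{D^-(x,y)}{S(x,y)S(y,x)}=\sum_{i,j\ge0}\kappa_{i,j}x^iy^j .$$

\begin{theorem}\label{main2}
Let $1\le r\le n$ and $0\le s\le n$, and let
$$(\nu_1,\ldots,\nu_{2r})=(0,1,\ldots,r-1,\ n-s,n-s+1,\ldots,n-s+r-1).$$
Then
$$P_n(r,s)=\Pf\bigl(\kappa_{\nu_i,\nu_j}\bigr)_{1\le i,j\le 2r}.$$
\end{theorem}

For example, let $n=5$, $r=2$ and $s=3$. The coefficients $\kappa_{0,1},\kappa_{0,2},\kappa_{0,3},\kappa_{1,2},\kappa_{1,3},\kappa_{2,3}$ are $42,147,282,161,314,161$, each divided by $A_5=429$. Hence
$$P_5(2,3)=\frac{42\cdot161-147\cdot314+282\cdot161}{429^2}=\frac{14}{429}.$$
This is correct, because the ASMs in question consist of a block of order $2$ and a block of order $3$, and $A_2A_3=14$.

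The link between the two theorems is the following limit.

\begin{theorem}\label{TW}
Let $\xi\in(0,1)$, and let
\begin{equation}\label{rs}
r=n\rho+\eta\beta t_n-\gamma u_n,\qquad s=n\sigma-\xi\beta t_n-\gamma u_n
\end{equation}
be integers, where $t_n\to t\in\mathbb R$ and $u_n\to u\in\mathbb R$. Then $P_n(r,s)\to F_2(u+t^2)$.
\end{theorem}

\subsection*{Guiding principles and their origins}

Two ideas organize the proof.
\begin{enumerate}
\item Fischer and Schreier-Aigner \cite{FSA} attach one variable to each row of a monotone triangle. If all but the first $r$ variables are set to $1$, their generating function encodes the distribution of row $r$, and $P_n(r,s)$ can be extracted from it by a contour integral. The result is a form of the multiple integral of Colomo and Pronko \cite{CP08}. We derive it by a residue argument of the type used in \cite{TW08}.

At the specialization that counts ASMs, the bialternant of \cite{FSA} has a symmetry of order three, which is a form of Stroganov's three-term relation \cite{Str06}. This symmetry and an identity of Okada \cite{Oka98} turn the integrand into a Pfaffian. The idea of passing from the multiple integral to a Pfaffian of coefficients of a fixed kernel is due to Li \cite{Li26}, who used it for square blocks.

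\item No formula for joint distributions is needed. The level lines can be resampled like random walk bridges, and Aggarwal and Huang \cite{AH23} proved that the Airy line ensemble is essentially determined by Brownian resampling and by the parabolic shape of its top curve. This strategy was applied to the stochastic six-vertex model in \cite{ACH24}. Our tightness proof builds on the resampling arguments of Corwin and Hammond \cite{CH14,CH16}, which were adapted to non-intersecting Bernoulli walks in \cite{DFF21}. As those results do not cover osculating paths, we give a complete proof.
\end{enumerate}

\subsection*{Outline}

In Section~\ref{gf}, we recall the generating function from \cite{FSA} and study its symmetry. Section~\ref{pf} contains the proof of Theorem~\ref{main2}. In Section~\ref{asy}, we deduce Theorem~\ref{TW} by the saddle point method, and in Section~\ref{ens}, we prove Theorem~\ref{main1}.

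\section{The generating function of monotone triangles}\label{gf}

We write $\Delta(z)=\prod_{i<j}(z_j-z_i)$, and $\asym$ for the signed sum over all permutations of the variables. The notation $1^l$ or $0^l$ stands for $l$ equal arguments.

\subsection{An antisymmetrizer and a bialternant}

A \emph{monotone triangle} is an array of integers whose $i$-th row is strictly increasing of length $i$, and in which consecutive rows weakly interlace. ASMs of order $n$ correspond to monotone triangles with bottom row $(0,1,\ldots,n-1)$: row $r$ lists the numbers $j-1$ for which the first $r$ entries of column $j$ sum to $1$. We need the case $u=v=1$, $w=-1$ of \cite[Theorem~3.1 and Sections~7.1--7.2]{FSA}.

\begin{theorem}[Fischer and Schreier-Aigner]\label{FSA}
There is a weight $\prod_{i=1}^r\omega_i(z_i)$ on monotone triangles with $r$ rows that has the following properties. Each $\omega_i$ is a Laurent polynomial that depends only on rows $i-1$ and $i$, with $\omega_i(1)=1$, and $\omega_1(z)$ is $z$ raised to the top entry. The generating function of the triangles with bottom row $k=(k_1<\cdots<k_r)$ is
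\begin{equation}\label{R}
R_k(z)=\frac1{\Delta(z)}\,\asym\Bigl[\prod_{i<j}S(z_i,z_j)\prod_i z_i^{k_i}\Bigr].
\end{equation}
Moreover, the symmetric polynomial $Z_N=R_{(0,1,\ldots,N-1)}$ is given by
\begin{equation}\label{bialt}
Z_N(z)=\prod_{i=1}^N\frac{z_i^N}{S(z_i,z_i)}\cdot\frac{\det\bigl((z_i-1)^j-(-1/z_i)^j\bigr)_{1\le i,j\le N}}{\Delta(z)}.
\end{equation}
\end{theorem}

Expanding \eqref{R} with respect to the variable that carries the exponent $k_1$ gives
\begin{equation}\label{Rrec}
R_k(z)=\sum_{j=1}^r z_j^{k_1}\prod_{l\ne j}\frac{S(z_j,z_l)}{z_l-z_j}\;R_{(k_2,\ldots,k_r)}(z_1,\ldots,\widehat{z_j},\ldots,z_r).
\end{equation}
Adding $1$ to all $k_i$ multiplies $R_k$ by $z_1\cdots z_r$. So for $k=(0,\ldots,N-1)$ and $z_1=0$, only the term $j=1$ survives, and
\begin{equation}\label{Z0}
Z_N(0,z_2,\ldots,z_N)=Z_{N-1}(z_2,\ldots,z_N).
\end{equation}
The form of the weight shows that $Z_N(z,1^{N-1})=h_N(z)$. In particular, $h_N(1)=h_{N+1}(0)=A_N$.

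Let $N_k$ be the number of ways to choose rows $r+1,\ldots,n$ of a monotone triangle with bottom row $(0,\ldots,n-1)$, given that row $r$ is $k$. Then
\begin{equation}\label{branch}
Z_n(w_1,\ldots,w_r,1^{n-r})=\sum_kN_kR_k(w),\qquad A_nP_n(r,s)=\sum_{k:\ k_r<n-s}N_kR_k(1^r).
\end{equation}
For the second formula, we have reflected the ASM so that the zero block lies in the top right corner.

\subsection{A symmetry of order three}

The map $\psi(z)=1-1/z$ has order three and sends $1\mapsto0\mapsto\infty\mapsto1$. Its fixed points are the roots of $S(z,z)$, and $S(x,y)=x(y-\psi(x))$. The function $\theta(z)=z+\psi(z)+\psi^2(z)$ is invariant under $\psi$ and has simple poles at $0,1,\infty$. With $\alpha(z)=z(1-z)$, we have
\begin{equation}\label{theta}
\theta(y)-\theta(x)=\frac{(y-x)S(x,y)S(y,x)}{\alpha(x)\alpha(y)},
\end{equation}
since both sides have the same zeros and poles in $y$ and are asymptotic to $y$ at infinity.

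For sequences $t,a,b$ of length $2r$, let $V_r(t;a,b)$ be the determinant whose $i$-th row is
$$(a_i,\ a_it_i,\ \ldots,\ a_it_i^{r-1},\ b_i,\ b_it_i,\ \ldots,\ b_it_i^{r-1}).$$
Functions are applied to sequences entry by entry.

\begin{lemma}\label{module}
\textup{(a)} For $1\le r\le n$, there is a constant $c$ such that, for $z=(z_1,\ldots,z_{2r})$,
$$V_r\bigl(\theta(z);q(z),p(z)\bigr)=c\,\Delta(z)\,Z_{n+r}(z,1^{n-r})\prod_i\alpha(z_i)^{1-r}.$$
\textup{(b)} We have $D^-(\psi(z),z)=z^{n-1}S(z,z)$.
\end{lemma}

\begin{proof}
Let $\cV_N$ be the space of Laurent polynomials $g$ with exponents in $[-N,N]$ that satisfy
\begin{equation}\label{trace}
g+g\circ\psi+g\circ\psi^2=0.
\end{equation}
The $N$ functions $(z-1)^j-(-1/z)^j$ in \eqref{bialt} lie in $\cV_N$, because $-1/z=\psi(z)-1$. They form a basis. Indeed, after subtracting a combination of them, an element $g$ of $\cV_N$ is regular at $\infty$. By \eqref{trace}, it is then regular at $0$ as well, so it is constant, and hence zero.

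Since $Z_N(1^N)=A_N\ne0$, the Wronskian of this basis does not vanish at $1$. Therefore $\cV_N$ has a basis whose elements vanish at $1$ to the exact orders $0,1,\ldots,N-1$. Let $\cV_{N,l}$ be the subspace of elements that vanish at $1$ to order at least $l$. We use the new basis in \eqref{bialt} and let $l$ of the variables tend to $1$. This shows that, for any $g_1,\ldots,g_{N-l}\in\cV_{N,l}$,
\begin{equation}\label{confl}
\det\bigl(g_j(z_i)\bigr)_{1\le i,j\le N-l}=c\,\Delta(z)\,Z_N(z,1^l)\prod_i\frac{S(z_i,z_i)(1-z_i)^l}{z_i^N},
\end{equation}
where $c\neq0$ if the $g_j$ are linearly independent.

Put $\mu(z)=S(z,z)(1-z)^{n-1}z^{-n-1}$. The case $l=N-1$ of \eqref{confl} gives $\mu p\in\cV_{n,n-1}$ and $\mu q\in\cV_{n+1,n}$. Multiplication by $\theta$ preserves \eqref{trace}. Hence $\theta^j\mu q$ and $\theta^j\mu p$ lie in $\cV_{n+r,n-r}$ for $0\le j<r$, and \eqref{confl} for these $2r$ functions is (a).

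For (b), consider
$$\mu(z)\mu(\psi(z))D^-(\psi(z),z)=\pm\frac{S(z,z)^2}{z^{n+1}(1-z)^2}\,D^-(\psi(z),z).$$
This is the determinant of the values of the vector $(\mu q,\mu p)$ at $\psi(z)$ and at $z$, so by \eqref{trace} it is invariant under $\psi$. It has at most a double pole at $1$, and therefore also at $0$ and at $\infty$. It follows that the Laurent polynomial $D^-(\psi(z),z)$ is $z^{n-1}$ times a polynomial of degree at most $2$. This polynomial vanishes at the two fixed points of $\psi$, and its value at $1$ is $D^-(0,1)=q(0)p(1)=1$.
\end{proof}

We also need the following companion of $\kappa$:
$$\kappa^+(x,y)=\frac{D^+(x,y)}{(1-x-y)(x+y-xy)}.$$

\begin{lemma}\label{kernel}
There are polynomials $\Pi$ and $\Pi^+$ such that
\begin{align}
\kappa(x,y)&=\frac{y^n}{S(y,x)}-\frac{x^n}{S(x,y)}+\Pi(x,y),\label{pf1}\\
\kappa^+(x,y)&=\frac1{1-x-y}+\frac{(xy)^n}{x+y-xy}+\Pi^+(x,y).\label{pf2}
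\end{align}
Furthermore,
\begin{equation}\label{inv}
\Pi(1/x,1/y)=-(xy)^{1-n}\Pi(x,y),\qquad \kappa(y,1/x)=-x^{1-n}\kappa^+(x,y).
\end{equation}
\end{lemma}

\begin{proof}
We have $S(\psi(y),y)=S(y,y)/y$. By Lemma~\ref{module}(b), the antisymmetric polynomial $D^-(x,y)-y^nS(x,y)+x^nS(y,x)$ therefore vanishes for $x=\psi(y)$. So it is divisible by $S(y,x)$ and by $S(x,y)$, which gives \eqref{pf1}.

Since $h_n$ is palindromic, $p(1/x)=x^{-n-1}p(x)$ and $q(1/x)=-x^{-n-1}q(x)$. This implies the second identity in \eqref{inv}, as well as $\kappa(1/x,1/y)=-(xy)^{1-n}\kappa(x,y)$. The difference of the two fractions in \eqref{pf1} has the latter property too, and hence so does $\Pi$. In particular, $\Pi$ has degree at most $n-1$ in each variable. Substituting \eqref{pf1} into the second identity in \eqref{inv} now gives \eqref{pf2}.
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{pf}

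The symbol $\oint$ includes a factor $1/(2\pi\ii)$ for each variable. All contours are positively oriented circles around $0$, and they are sufficiently small unless we say otherwise. Signs $\pm$ depend only on $r$.

\subsection{From the antisymmetrizer to a multiple integral}

Column operations show that
\begin{equation}\label{Vrec}
V_r(t;a,b)\big|_{t_2=t_1}=\pm(a_1b_2-b_1a_2)\prod_{i\ge3}(t_i-t_1)\cdot V_{r-1},
\end{equation}
where $V_{r-1}$ is formed with the indices $3,\ldots,2r$. Define
$$Q_r(z_1,\ldots,z_{2r})=\frac{V_r(\theta(z);1^{2r},z)}{\Delta(z)}\prod_i\alpha(z_i)^{r-1},\qquad Q_0=1.$$
As $\alpha\theta$ is a cubic polynomial, $Q_r$ is a symmetric polynomial of degree at most $r-1$ in each variable. By \eqref{Vrec} and \eqref{theta},
\begin{equation}\label{Qrec}
Q_r(a,\psi(a),z_3,\ldots,z_{2r})=\pm a^{1-r}\prod_{i\ge3}S(z_i,a)\cdot Q_{r-1}(z_3,\ldots,z_{2r}).
\end{equation}

\begin{lemma}\label{proj}
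For integers $k_1<\cdots<k_r$,
$$\frac1{r!}\oint\frac{\Delta(w)^2\,R_k(w)\,Q_r(w,0^r)}{\prod_{i\ne j}S(w_i,w_j)\prod_i(1-w_i)^r}\,dw=\begin{cases}\pm R_k(1^r),&k_r<0,\\0,&k_r\ge0.\end{cases}$$
\end{lemma}

\begin{proof}
For $y_1,\ldots,y_r$ near $0$, let
$$I_k(y)=\oint\prod_{i<l}\frac{w_l-w_i}{S(w_l,w_i)}\cdot\frac{Q_r(w,y)}{\prod_{i,j}S(w_i,y_j)}\prod_iw_i^{k_i}\,dw .$$
By \eqref{R} and symmetry, the left-hand side in the lemma is $I_k(0)$. If $k_r\ge0$, the integrand is holomorphic in $w_r$, and the integral vanishes.

Let $k_r<0$, and put $a_j=1/(1-y_j)$. Then $y_j=\psi(a_j)$ and $S(w,y_j)=1-w/a_j$. We prove
\begin{equation}\label{Ik}
I_k(y)=\pm a_1\cdots a_r\,R_k(a)
\end{equation}
by induction on $r$, the case $r=0$ being trivial. We may assume that the $y_j$ are distinct. Fix distinct values of $w_2,\ldots,w_r$ on their circles. The integrand is $O(w_1^{-2})$ at infinity. So the integral over $w_1$ is minus the sum of the residues at the simple poles $w_1=\psi(w_l)$, $l\ge2$, and $w_1=a_j$.

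We claim that the residue at $w_1=\psi(w_l)$ is holomorphic in $w_l$ inside its circle. For $i\ne1,l$, the factor $(w_i-w_1)/S(w_i,w_1)$ becomes $S(w_l,w_i)/(w_l-w_i)$, and its denominator cancels against the factor $w_l-w_i$ of the integrand. At $w_l=0$, we count orders:
\begin{itemize}
\item the residue of $(w_l-w_1)/S(w_l,w_1)$ has a double pole;
\item $Q_r(w,y)/\prod_jS(w_1,y_j)$ has a zero, as it is $O(1/w_1)$;
\item $w_1^{k_1}w_l^{k_l}$ has a zero of order $k_l-k_1\ge1$.
\end{itemize}
This proves the claim, so these residues integrate to zero.

At $w_1=a_j$, we use \eqref{Qrec} together with
$$\frac{w_l-a_j}{S(w_l,y_j)}=-a_j,\qquad \frac{S(y_l,a_j)}{S(a_j,y_l)}=\frac{S(a_j,a_l)}{a_l-a_j}.$$
The result is
$$I_k(y)=\pm\sum_ja_j^{k_1+1}\prod_{l\ne j}\frac{S(a_j,a_l)}{a_l-a_j}\;I_{(k_2,\ldots,k_r)}(y_1,\ldots,\widehat{y_j},\ldots,y_r).$$
Comparison with \eqref{Rrec} proves \eqref{Ik}.
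\end{proof}

Put $m=n-s$. We apply the lemma to $(k_1-m,\ldots,k_r-m)$ and use \eqref{branch} to obtain
\begin{equation}\label{MIR}
A_nP_n(r,s)=\pm\frac1{r!}\oint\frac{\Delta(w)^2\,Z_n(w,1^{n-r})\,Q_r(w,0^r)}{\prod_{i\ne j}S(w_i,w_j)\prod_iw_i^m(1-w_i)^r}\,dw .
\end{equation}

\subsection{From the multiple integral to a Pfaffian}

We use Okada's identity \cite{Oka98},
\begin{equation}\label{okada}
\Pf\left(\frac{(a_ib_j-b_ia_j)(a'_ib'_j-b'_ia'_j)}{t_j-t_i}\right)_{1\le i,j\le 2r}=\frac{V_r(t;a,b)\,V_r(t;a',b')}{\Delta(t)}.
\end{equation}
It can be checked quickly. Both sides are alternating in the indices. As functions of $t_1$, they vanish at infinity and have at most simple poles at $t_2,\ldots,t_{2r}$. The residues at $t_1=t_2$ agree by \eqref{Vrec} and induction.

We choose $t=\theta(z)$, $(a,b)=(1^{2r},z)$ and $(a',b')=(q(z),p(z))$. By \eqref{theta}, the entries of the Pfaffian are $\alpha(z_i)\alpha(z_j)\kappa(z_i,z_j)$. On the right-hand side, we use the definition of $Q_r$, Lemma~\ref{module}(a) and \eqref{theta}. The powers of $\alpha$ cancel, and we get
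\begin{equation}\label{bigpf}
\Pf\bigl(\kappa(z_i,z_j)\bigr)_{1\le i,j\le2r}=c\,\frac{\Delta(z)\,Q_r(z)\,Z_{n+r}(z,1^{n-r})}{\prod_{i\ne j}S(z_i,z_j)}.
\end{equation}

Write $z=(y_1,\ldots,y_r,w_1,\ldots,w_r)$ and extract the coefficient of $\prod_iz_i^{\nu_i}$. On the left, this gives $\Pf(\kappa_{\nu_i,\nu_j})$. The right-hand side is $\Delta(y)$ times a power series, so the coefficient of $y_1^0y_2^1\cdots y_r^{r-1}$ is the value of that series at $y=0$. By \eqref{Z0}, this value is
$$F(w)=c\,\frac{\Delta(w)\,Q_r(w,0^r)\,Z_n(w,1^{n-r})}{\prod_{i\ne j}S(w_i,w_j)}\prod_i\frac{w_i^r}{(1-w_i)^r}.$$
Since $F$ is antisymmetric, its coefficient of $w_1^m\cdots w_r^{m+r-1}$ is $\pm\frac1{r!}\oint\Delta(w)F(w)\prod_iw_i^{-m-r}dw$. Comparing with \eqref{MIR}, we conclude that
\begin{equation}\label{uptoc}
\Pf(\kappa_{\nu_i,\nu_j})=c_{n,r}\,P_n(r,s),
\end{equation}
where $c_{n,r}$ does not depend on $s$.

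\subsection{Further manipulations: a change of basis}

We now determine $c_{n,r}$ and prepare the formula for asymptotic analysis. For $0\le i,j<r$, let
$$f_i(y)=\frac{(1-y)^s}{y^{r-i}},\qquad e_j(x)=\frac{(1-x)^{r-1-j}}{x^s},$$
and define three $r\times r$ matrices by
\begin{align*}
\bA_{i,j}&=\oint f_i(y)f_j(y')\,\kappa(y,y')\,dy\,dy',\\
\bB_{i,j}&=\oint f_i(y)e_j(x)\,\kappa^+(x,y)\,dx\,dy,\\
\bC_{i,j}&=\oint e_i(x)e_j(x')\,\kappa(x,x')\,dx\,dx'.
\end{align*}
In $\bB$, the circle for $x$ has any radius less than $1$, and the circle for $y$ is sufficiently small depending on that radius.

\begin{prop}\label{fred}
We have $c_{n,r}=1$, and
$$P_n(r,s)^2=\det\left(I_{2r}-\begin{pmatrix}\bB&\bA\\ \bC&\bB^{T}\end{pmatrix}\right).$$
\end{prop}

\begin{proof}
Consider the skew form $\Omega(f,g)=\oint f(y)g(w)\kappa(y,w)\,dy\,dw$ on Laurent polynomials modulo polynomials. Then $\kappa_{i,j}=\Omega(z^{-i-1},z^{-j-1})$. Put $g_j(w)=w^{-m-1}(1-1/w)^{r-1-j}$. We pass from the monomials $z^{-\nu_i-1}$ to $f_0,\ldots,f_{r-1},g_0,\ldots,g_{r-1}$. After reversing the order in both groups, the transition matrix is triangular, and its determinant is $(-1)^{\binom r2}$. By definition, $\Omega(f_i,f_j)=\bA_{i,j}$.

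In $\Omega(f_i,g_j)$, we enlarge the circle for $w$ to $|w|=2$. The only pole crossed is $w=1/(1-y)$. By \eqref{pf1}, the residue of $g_j(w)\kappa(y,w)$ there is $-(1-y)^{-s}y^{r-1-j}$, so this pole contributes $\delta_{i,j}$. In the remaining integral, we substitute $w=1/x$ and use \eqref{inv}. This gives $\Omega(f_i,g_j)=\delta_{i,j}-\bB_{i,j}$.

Since $y^n/S(y,x)=\sum_{l\ge0}y^{n+l}(1-x)^l$, the coefficients of $x^ay^b$ in $\kappa$ and in $\Pi$ agree whenever $|a-b|<n$. Only such coefficients enter $\Omega(g_i,g_j)$ and $\bC_{i,j}$, so we may replace $\kappa$ by $\Pi$ in both. Inverting both variables and using \eqref{inv} gives $\Omega(g_i,g_j)=-\bC_{i,j}$. By \eqref{uptoc},
\begin{equation}\label{block}
c_{n,r}P_n(r,s)=(-1)^{\binom r2}\Pf\begin{pmatrix}\bA&I-\bB\\-(I-\bB)^T&-\bC\end{pmatrix}.
\end{equation}

Let $s=0$. Then $e_j$ is a polynomial, so $\bC=0$. Also $\bB=0$: with the middle term of \eqref{pf2}, the integrand is holomorphic in $y$, and with the other two terms, it is holomorphic in $x$. So the right-hand side of \eqref{block} is $1$. As $P_n(r,0)=1$, we get $c_{n,r}=1$.

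Finally, we square \eqref{block} and multiply the matrix from the right by $\left(\begin{smallmatrix}0&-I\\I&0\end{smallmatrix}\right)$, which has determinant $1$.
\end{proof}

Together with \eqref{uptoc}, this proves Theorem~\ref{main2}.

\section{From the Pfaffian to the Tracy--Widom distribution}\label{asy}

In this section, we prove Theorem~\ref{TW}. The integers $r,s$ are as in \eqref{rs}, and $n$ is large. The letters $c,C$ denote positive constants that do not depend on $n$ or on the matrix indices.

\subsection{The growth of the kernels}

On the open unit disk, let $\delta(z)=\sqrt{1-z+z^2}$ with $\delta(0)=1$, and define $G$ by
$$G'(z)=\frac{1-\delta(z)}{z(1-z)}=\frac1{1+\delta(z)},\qquad G(\tfrac12)=0 .$$
On $(0,1)$, the function $G$ is increasing, and $G(x)+G(1-x)=0$.

\begin{lemma}\label{growth}
The functions $E_n^\pm(x,y)=e^{-nG(x)-nG(y)}D^\pm(x,y)$ are bounded, uniformly in $n$, on compact subsets of $\{|x|<1,\ |y|<1\}$. Moreover, $E_n^+(\xi,\eta)=1-\xi\eta$.
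\end{lemma}

\begin{proof}
By \eqref{h}, $h_n(z)$ is proportional to the coefficient of $t^{n-1}$ in $(1-t)^{-n}(1-zt)^{-n}$. Thus $e^{-\ii(n-1)\vartheta}h_n(e^{2\ii\vartheta})$ is proportional to the Gegenbauer polynomial $C^{(n)}_{n-1}(\cos\vartheta)$, which has $n-1$ zeros in $0<\vartheta<\pi$. So all zeros of $h_n$ lie on the unit circle. Hence $m_n=h_n'/(nh_n)$ satisfies $|m_n(z)|\le1/(1-|z|)$, and $m_n'$ is locally uniformly bounded in the disk as well.

Formula \eqref{h} also gives the hypergeometric equation
$$z(1-z)h_n''+(2-2n-2z)h_n'+n(n-1)h_n=0.$$
Dividing by $n^2h_n$, we find $\alpha m_n^2-2m_n+1=O(1/n)$, and therefore $(1-\alpha m_n)^2=\delta^2+O(1/n)$, locally uniformly. The function $\delta$ has no zeros in the disk, and $1-\alpha m_n$ and $\delta$ agree at $0$. So $1-\alpha m_n=\delta+O(1/n)$. Using the maximum principle near $0$, we get $m_n=G'+O(1/n)$, and thus
$$h_n(z)=h_n(\tfrac12)\,e^{nG(z)+O(1)}.$$
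It follows that $|p(x)q(y)|\le C\,p(\frac12)q(\frac12)\,|e^{nG(x)+nG(y)}|$ on compact sets. By \eqref{pf2}, $D^+(x,1-x)=1-x(1-x)$. For $x=\frac12$, this gives $p(\frac12)q(\frac12)=\frac38$, and for $x=\xi$, it gives the last assertion.
\end{proof}

By Cauchy's estimates, the $E_n^\pm$ are locally equicontinuous. Since $E_n^-$ is antisymmetric, $E_n^-(x,y)/(y-x)$ is locally uniformly bounded too.

\subsection{The saddle point}

Let
$$\Phi(x)=e^{nG(x)}\frac{(1-x)^r}{x^s},\qquad\Psi(y)=e^{nG(y)}\frac{(1-y)^s}{y^r},$$
so that $\Phi(\xi)\Psi(\eta)=1$. The next lemma shows that circles can serve as contours of descent.

\begin{lemma}\label{saddle}
Put $x=\xi e^{\eta v/\gamma}$ and $y=\eta e^{\xi v'/\gamma}$. For fixed $v$ and $v'$,
$$\frac{\Phi(x)}{\Phi(\xi)}\to e^{-v^3/3-tv^2+uv},\qquad\frac{\Psi(y)}{\Psi(\eta)}\to e^{-v'^3/3+tv'^2+uv'}.$$
For every sufficiently large $b$, there is a $C$ such that
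$$\left|\frac{\Phi(x)}{\Phi(\xi)}\right|\le Ce^{-|v|^2},\qquad\left|\frac{\Psi(y)}{\Psi(\eta)}\right|\le Ce^{-|v'|^2}$$
whenever $\re v=\re v'=-b$, $|\im v|\le\pi\gamma/\eta$ and $|\im v'|\le\pi\gamma/\xi$.
\end{lemma}

\begin{proof}
Exchanging $(r,\xi,t_n)$ with $(s,\eta,-t_n)$ interchanges $\Phi$ and $\Psi$, so it suffices to treat $\Phi$. Write $x=\xi e^\zeta$ and $\lambda=\log((1-x)/\eta)$. By \eqref{rs},
\begin{equation}\label{logPhi}
\log\frac{\Phi(x)}{\Phi(\xi)}=n\phi(\zeta)+\beta t_n(\eta\lambda+\xi\zeta)+\gamma u_n(\zeta-\lambda),
\end{equation}
where $\phi(\zeta)=G(x)-G(\xi)+\rho\lambda-\sigma\zeta$. By \eqref{rhosigma}, the linear function $\ell(x)=1-\rho x-\sigma(1-x)$ satisfies
$$\ell(x)=\frac{1+\eta+(\xi-\eta)x}{2d},\qquad \delta(x)^2-\ell(x)^2=\frac{3(x-\xi)^2}{4d^2}.$$
Therefore
\begin{equation}\label{phi}
\phi'(\zeta)=\frac{\ell(x)-\delta(x)}{1-x}=-\frac{3(x-\xi)^2}{4d^2(1-x)(\ell(x)+\delta(x))}=-\frac{3\xi^2}{8d^3\eta}\,\zeta^2+O(\zeta^3).
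\end{equation}
Also, $\eta\lambda+\xi\zeta=-\xi\zeta^2/(2\eta)+O(\zeta^3)$ and $\zeta-\lambda=\zeta/\eta+O(\zeta^2)$. Substituting $\zeta=\eta v/\gamma$ proves the limit. These expansions also show that the last two terms of \eqref{logPhi} are $O(|v|^2+|v|)$ for $-1\le\re\zeta\le0$ and $|\im\zeta|\le\pi$, with a constant that does not depend on $b$.

Next, we show that $\re\phi(\ii\vartheta)$ is strictly decreasing for $0\le\vartheta\le\pi$. For $x=\xi e^{\ii\vartheta}$, we have $(x-\xi)^2=-4\xi x\sin^2(\vartheta/2)$, and so
$$\phi'(\ii\vartheta)=\frac{3\xi\sin^2(\vartheta/2)}{d^2}\left(\frac{(1-x)\ell(x)}x+\frac{(1-x)\delta(x)}x\right)^{-1}.$$
We claim that both summands in the parentheses have negative imaginary part in the open upper half of the unit disk. For the first, the imaginary part is
$$-\frac{\im x}{2d}\left(\frac{1+\eta}{|x|^2}+\xi-\eta\right)<0.$$
The square of the second is $(J-1)(J-2)$, where $J=x+1/x$ lies in the lower half-plane. This product is never in $[0,\infty)$, so the second summand is never real. It is asymptotic to $1/x$ as $x\to0$, which determines the sign and proves the claim. Hence $\frac{d}{d\vartheta}\re\phi(\ii\vartheta)=-\im\phi'(\ii\vartheta)<0$ for $0<\vartheta<\pi$. By conjugation, $\re\phi(\ii\vartheta)<0$ for $0<|\vartheta|\le\pi$.

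By \eqref{phi}, there is a $\vartheta_0>0$ such that $\re\phi'(-\epsilon+\ii\vartheta)\ge c\vartheta^2-C\epsilon^2$ for $|\vartheta|\le\vartheta_0$ and small $\epsilon\geq0$. Integrating in $\epsilon$ gives
$$\re\phi(-\epsilon+\ii\vartheta)\le-c\epsilon\vartheta^2+C\epsilon^3 .$$
For small $\epsilon$, this also holds for $\vartheta_0\le|\vartheta|\le\pi$, because there the left-hand side is at most a negative constant. As $n/\gamma^3$ is constant, we obtain $n\re\phi(\zeta)\le-cb(\im v)^2+Cb^3$, with $c,C$ independent of $b$. For large $b$, this dominates the other terms of \eqref{logPhi}, and the bound follows.
\end{proof}

\subsection{The limit of the determinant}

Transposition shows that $P_n(r,s)=P_n(s,r)$, so we may assume $\xi\le\frac12$. Then $0<\sigma\le\rho<\frac12$ and $G(\eta)\ge0$. Since $2d\ge\sqrt3$, we also have
\begin{equation}\label{sigma}
\sigma=\frac{3\xi^2}{2d(2d+1+\eta)}\le\xi^2 .
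\end{equation}
We conjugate the matrix in Proposition~\ref{fred} by a diagonal matrix, so that its blocks are replaced by
$$\widetilde\bA_{i,j}=\frac{\bA_{i,j}}{\eta^{i+j}\Psi(\eta)^2},\qquad\widetilde\bB_{i,j}=\eta^{j-i}\bB_{i,j},\qquad\widetilde\bC_{i,j}=\frac{\eta^{i+j}\bC_{i,j}}{\Phi(\xi)^2}.$$

\begin{lemma}\label{entries}
We have
$$|\widetilde\bA_{i,j}|,\ |\widetilde\bC_{i,j}|\le C\gamma^{-2}e^{-c(i+j)/\gamma},\qquad|\widetilde\bB_{i,j}|\le C\gamma^{-1}e^{-c(i+j)/\gamma}.$$
If $\xi i/\gamma\to a$ and $\xi j/\gamma\to a'$, then
$$\frac\gamma\xi\,\widetilde\bB_{i,j}\to e^{t(a-a')}K_{\Ai}(u+t^2+a,\ u+t^2+a').$$
\end{lemma}

\begin{proof}
Fix a large $b>|t|$ and use the coordinates of Lemma~\ref{saddle}. Let $\Gamma$ be the circle $\re v=-b$ in the $x$-plane. Let $\Gamma_1$ and $\Gamma_2$ be the circles $\re v'=-b$ and $\re v'=-b-1$ in the $y$-plane. Every point has distance at least $c/\gamma$ from one of $\Gamma_1$ and $\Gamma_2$. For $x\in\Gamma$ and $y\in\Gamma_1\cup\Gamma_2$, we have
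$$|1-x|\ge\eta e^{c/\gamma},\qquad |y|\le\eta e^{-c/\gamma},\qquad 1-|x|-|y|\ge c/\gamma .$$
So Lemma~\ref{saddle} gives
\begin{equation}\label{bounds}
\bigl|e_j(x)e^{nG(x)}\bigr|\le C\,\Phi(\xi)\eta^{-j}e^{-cj/\gamma-|v|^2},\qquad\bigl|f_i(y)e^{nG(y)}\bigr|\le C\,\Psi(\eta)\eta^{i}e^{-ci/\gamma-|v'|^2}.
\end{equation}
Each change of variable to $v$ or $v'$ contributes a factor $O(1/\gamma)$.

\emph{The block $\bC$.} For $|x|,|x'|\le\frac12$, we have $|S(x,x')|\ge\frac14$. So both contours can be moved to $\Gamma$, and the bound follows from \eqref{bounds} and Lemma~\ref{growth}.

\emph{The block $\bB$.} Let $x$ run over $\Gamma$, and put $y_0=-x/(1-x)$. For each $x$, we enlarge the circle for $y$ to whichever of $\Gamma_1,\Gamma_2$ is farther from $y_0$. The only pole that can be crossed is $y_0$. By \eqref{pf2}, the residue there is
$$x^{n-s}\,y_0^{\,n-r+i}\,(1-x)^{r-s-2-j}.$$
If the pole is crossed, then $|y_0|\le\eta e^{-c/\gamma}$. As $|x|\le\frac12$, the contribution of the residues to $\widetilde\bB_{i,j}$ is at most $C\,2^{-n+s+|r-s|}e^{-c(i+j)/\gamma}$. This is exponentially small in $n$, because $s+|r-s|=n\rho+o(n)$.

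On the new contours, $|x+y-xy|=|1-x||y-y_0|\ge c/\gamma$. In a fixed neighbourhood of $(\xi,\eta)$, this quantity is at least $c$. Hence $|x+y-xy|^{-1}\le C(1+|v|+|v'|)$ everywhere on the contours. The bound for $\widetilde\bB$ now follows from \eqref{bounds} and Lemma~\ref{growth}, and we may also apply dominated convergence. For fixed $v,v'$,
$$\frac{E^+_n(x,y)}{x+y-xy}\to1,\qquad\frac{\gamma(1-x-y)}{\xi\eta}\to-(v+v'),\qquad\Bigl(\frac y\eta\Bigr)^i\to e^{av'},\qquad\Bigl(\frac\eta{1-x}\Bigr)^j\to e^{a'v}.$$
Thus
$$\frac\gamma\xi\,\widetilde\bB_{i,j}\to\frac1{(2\pi\ii)^2}\iint\frac{e^{-v^3/3-tv^2+(u+a')v}\;e^{-v'^3/3+tv'^2+(u+a)v'}}{-(v+v')}\,dv'\,dv,$$
with both integrals taken upwards along vertical lines. Here the limit of the inner integral is the same on $\re v'=-b$ and on $\re v'=-b-1$, so the choice of circle does not matter. We write $-1/(v+v')=\int_0^\infty e^{\lambda(v+v')}d\lambda$ and use
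$$\frac1{2\pi\ii}\int_{\re v=-b}e^{-v^3/3-tv^2+zv}\,dv=e^{-tz-2t^3/3}\Ai(z+t^2)$$
for $t$ and for $-t$. This gives the stated limit.

\emph{The block $\bA$.} We have
$$\kappa(y,y')=\frac{D^-(y,y')}{y'-y}\left(\frac1{S(y',y)}-\frac1{S(y,y')}\right).$$
By symmetry, it suffices to treat the first of the two terms. With $y'$ small, we move $y$ to $\Gamma_1$ without crossing a pole. Put $y_1=1/(1-y)$. For each $y\in\Gamma_1$, we move $y'$ to whichever of $\Gamma_1,\Gamma_2$ is farther from $y_1$. As before, $1/|S(y',y)|$ grows at most linearly in the rescaled variables. So the double integral satisfies the required bound, by \eqref{bounds} and the remark after Lemma~\ref{growth}.

If the pole $y'=y_1$ is crossed, then $|y_1|<|y|$. By Lemma~\ref{module}(b), $D^-(y,y_1)/(y_1-y)=y_1^n$. Since $(1-y)(1-y_1)=-y$, the modulus of the residue is
$$|y|^{s-r+i}\,|y_1|^{n+1-r+j}\le|y|^{n+s-2r+i+j}.$$
We have $n+s-2r>0$ and $\Psi(\eta)\ge\xi^s\eta^{-r}$. So the residues contribute at most $C\eta^n\xi^{-2s}e^{-c(i+j)/\gamma}$ to $\widetilde\bA_{i,j}$. By \eqref{sigma} and $\xi\log(1/\xi)\le1/e$,
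$$\eta^n\xi^{-2s}\le\exp\bigl(-n\xi(1-2/e)+o(n)\bigr),$$
which is exponentially small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TW}]
Expand the determinant in Proposition~\ref{fred} into principal minors of the conjugated matrix. By Lemma~\ref{entries} and Hadamard's inequality, the minors of size $l$ contribute at most $C^ll^{l/2}/l!$ in absolute value, and this is summable. For fixed $l$, their sum is a Riemann sum of mesh $\xi/\gamma$ with an exponentially decaying majorant, and $r/\gamma\to\infty$. So the determinant converges to the Fredholm determinant of the limiting $2\times2$ block kernel on $(0,\infty)$.

The off-diagonal blocks of this kernel vanish. The factor $e^{t(a-a')}$ does not affect principal minors, so each diagonal block has Fredholm determinant $F_2(u+t^2)$. Hence $P_n(r,s)^2\to F_2(u+t^2)^2$. As $P_n(r,s)\ge0$, the theorem follows.
\end{proof}

\section{From the Tracy--Widom distribution to the Airy line ensemble}\label{ens}

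We now prove Theorem~\ref{main1}. For $r,s$ as in \eqref{rs}, we have $P_n(r,s)=\PP(X_1^n(t_n)\le u_n)$. Call $t$ a \emph{grid time} if $n(\rho-\sigma)+\beta t$ is an integer. Rounding $t$ to a grid time changes $X_k^n(t)$ by $O(1/\gamma)$. So Theorem~\ref{TW} implies that
\begin{equation}\label{onept}
\text{for each }t\in\mathbb R,\text{ the law of }X^n_1(t)+t^2\text{ converges to }F_2 .
\end{equation}
This is all that we use from the previous sections.

\subsection{Resampling and monotonicity}

A \emph{walk} is a function $L$ on an integer interval with steps $\pm1$ and $L(\tau)\equiv\tau\pmod2$. A \emph{bridge} is a uniformly random walk with prescribed endpoints. We write $L\succ L'$ if
$$L(\tau)+L(\tau+1)>L'(\tau)+L'(\tau+1)\quad\text{for all }\tau .$$
This means that $L\ge L'$ and that the two walks share no edge. It holds in particular if $L>L'$ everywhere.

Put $L_k=-\Lambda_k$. For integers $a<b$ of absolute value less than $n-k$, let $\cF_k(a,b)$ be the $\sigma$-algebra generated by all $L_i(\tau)$ except those with $i\le k$ and $a<\tau<b$.

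\begin{lemma}\label{gibbs}
\textup{(a)} Given $\cF_k(a,b)$, the walks $L_1,\ldots,L_k$ on $[a,b]$ are independent bridges conditioned on $L_1\succ\cdots\succ L_k\succ L_{k+1}$. We call $L_{k+1}$ the floor.

\textup{(b)} Such a conditioned family of bridges decreases stochastically if endpoints are lowered or the floor is removed, provided that both sets of configurations are non-empty.
\end{lemma}

\begin{proof}
Let $(r',s')$ be $(r+1,s)$ or $(r,s+1)$. Then $H(r,s)<i\le H(r',s')$ if and only if $\Lambda_i(r-s)=r+s$ and $\Lambda_i(r'-s')=r+s-1$. So each increment of $H$ counts the level lines that use a certain edge, and the condition on the increments says exactly that $L_1\succ L_2\succ\cdots$.

The boundary values of $H$ impose nothing further on the resampled walks. Indeed, $\Lambda_1(\tau)\ge|\tau|$ holds on $[a,b]$ as soon as it holds at $a$ and $b$. On the sides $r=n$ and $s=n$, the relevant values of $H$ exceed $k$ and do not change. This proves (a).

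The $k$-tuples of walks form a distributive lattice under pointwise maximum and minimum. Two walks cannot cross in the interior of an edge. So these operations commute with $L\mapsto L(\tau)+L(\tau+1)$ and preserve the relation $\succ$. Let $\mathcal W$ and $\mathcal W'$ be the sets of configurations for the lower and the higher boundary data. Then $\mathcal W\wedge\mathcal W'\subseteq\mathcal W$ and $\mathcal W\vee\mathcal W'\subseteq\mathcal W'$. We use the inequality $|\mathcal X||\mathcal Y|\le|\mathcal X\vee\mathcal Y||\mathcal X\wedge\mathcal Y|$ for finite subsets of a distributive lattice \cite{AD78}. For an increasing event $\mathcal U$, it gives $|\mathcal W\cap\mathcal U|\,|\mathcal W'|\le|\mathcal W'\cap\mathcal U|\,|\mathcal W|$, which is (b).
\end{proof}

For a function $L$ on $[a,b]$, let $\overline L$ be its \emph{chord}, the linear function with the same values at $a$ and $b$.

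\begin{lemma}\label{chord}
There is a constant $C_k$, depending only on $k$, such that
\begin{equation}\label{low}
\EE\Bigl[\bigl(\max_{[a,b]}(\overline{L_k}-L_k)\bigr)^4\Bigm|\cF_k(a,b)\Bigr]\le C_k(b-a)^2 .
\end{equation}
On the event that $L_{k+1}\le\overline{L_1}$ on $[a,b]$, we also have
\begin{equation}\label{up}
\EE\Bigl[\bigl(\max_{[a,b]}(L_1-\overline{L_1})\bigr)^4\Bigm|\cF_k(a,b)\Bigr]\le C_k(b-a)^2 .
\end{equation}
\end{lemma}

\begin{proof}
A bridge $B$ on $[a,b]$ with any endpoints satisfies $\EE\max|B-\overline B|^4\le C(b-a)^2$ with an absolute constant, by the maximal inequality for sampling without replacement \cite{Ser74}. Choose a positive even integer $g=O_k(\sqrt{b-a})$ such that $\max|B-\overline B|<g/2$ with probability at least $1-1/(2k)$.

For \eqref{low}, remove the floor and lower the endpoints of the $i$-th walk to those of $L_k-ig$. For \eqref{up}, keep the floor and raise the endpoints of the $i$-th walk to those of $L_1+(k+1-i)g$. In both cases, independent bridges with the new endpoints satisfy the required conditions with probability at least $\frac12$. So conditioning at most doubles the expectation of a non-negative function. Both bounds now follow from Lemma~\ref{gibbs}(b).
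\end{proof}

The rescaling \eqref{X} is affine and $\beta/\gamma^2$ is constant. Hence the lemma also holds for the curves $X_k^n$ and grid times $a<b$, with a different constant. By summing over the possible values, \eqref{low} extends to random times $a<b$ for which each event $\{a=a_0,\,b=b_0\}$ lies in $\cF_k(a_0,b_0)$. From now on, fixed times are rounded to the grid where necessary.

\subsection{Tightness}

\begin{lemma}\label{bounded}
For all $k$ and $T$, the random variables $\max_{[-T,T]}|X_k^n|$ are tight.
\end{lemma}

\begin{proof}
\emph{Upper bound.} It suffices to consider $X_1^n$. Let $M$ be large, let $a$ be the first grid time in $[-T,T]$ with $X_1^n(a)\ge M$, and let $b=T+2$. If $a$ exists and $X_1^n(b)\ge-\sqrt M$, then the chord of $X_1^n$ over $[a,b]$ is at least $M/(2T+3)-\sqrt M$ at time $T+1$. By \eqref{low} and Markov's inequality,
$$\PP(a\text{ exists})\le\PP\bigl(X_1^n(T+2)<-\sqrt M\bigr)+\PP\Bigl(X_1^n(T+1)\ge\frac M{2T+3}-2\sqrt M\Bigr)+\frac{C}{M^2}.$$
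By \eqref{onept}, this is small for large $M$, uniformly for large $n$.

\emph{Lower bound.} It suffices to consider $X_{k+1}^n$ with $k\ge1$. Let $\epsilon>0$, and take chords over $I=[T,T+2w]$. At the midpoint of $I$, the difference $X_1^n-\overline{X_1^n}$ equals $w^2$ plus a fixed linear combination of three variables whose laws tend to $F_2$. So for large $w$, and then for large $n$, this difference exceeds $w^2/2$ with probability at least $1-\epsilon$. By \eqref{up},
$$\PP\bigl(X^n_{k+1}\le\overline{X_1^n}\text{ on }I\bigr)\le\epsilon+Cw^{-6}.$$
Fix $w$ such that the right-hand side is at most $2\epsilon$. The endpoints of the chord are tight. Hence there is an $M$ such that, with probability at least $1-3\epsilon$, we have $X_{k+1}^n\ge-M$ at some grid time in $I$. The same holds for $-I$.

Let $a$ be the first such time in $-I$, and let $b$ be the last such time in $I$. The chord of $X_{k+1}^n$ over $[a,b]$ is at least $-M$. By \eqref{low}, applied with $k+1$ in place of $k$,
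$$\PP\Bigl(\min_{[-T,T]}X^n_{k+1}<-M-M'\Bigr)\le6\epsilon+\frac{C(T+2w)^2}{M'^4}.$$
This is at most $7\epsilon$ for large $M'$.
\end{proof}

\begin{lemma}\label{tight}
Each sequence $(X_k^n)_n$ is tight in $C([-T,T])$. If $X_k$ is a subsequential limit and $|t|\le T-1$, then the random variables $(X_k(t+h)-X_k(t))/\sqrt{|h|}$, $0<|h|\le1$, form a tight family.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $|X_k^n|\le M$ on $[-T-2,T+2]$. Let $t$ and $t+h$ be grid times in $[-T,T]$ with $0<|h|\le1$, and put $Y_j=X_k^n(t+2^jh)-X_k^n(t)$. Let $\epsilon_j$ be the maximum of $\overline{X_k^n}-X_k^n$ on the interval between $t$ and $t+2^jh$. Then $Y_{j-1}\ge Y_j/2-\epsilon_j$. Choose $J$ with $1<2^J|h|\le2$. On $\mathcal E$, iteration gives
$$Y_0\ge-2M|h|-\sum_{j=1}^J2^{1-j}\epsilon_j .$$
By \eqref{low}, $\|\epsilon_j\|_4\le C\sqrt{2^j|h|}$, so the right-hand side has $L^4$-norm $O(\sqrt{|h|})$. Exchanging the roles of $t$ and $t+h$ bounds $Y_0$ from above in the same way. Thus
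$$\EE\bigl[\mathbf 1_{\mathcal E}\,|X_k^n(t+h)-X_k^n(t)|^4\bigr]\le C_Mh^2 .$$
This extends to all times by linear interpolation. By Kolmogorov's criterion, $\mathbf 1_{\mathcal E}X_k^n$ is tight. By Lemma~\ref{bounded}, $\PP(\mathcal E)$ is close to $1$ for large $M$. Both assertions follow.
\end{proof}

\subsection{Identification of the limit}

Let $X=(X_1,X_2,\ldots)$ be a joint subsequential limit of the curves $X_k^n$ for locally uniform convergence. Then $X_1\ge X_2\ge\cdots$. All Brownian bridges below have variance $2$ per unit time.

Consider a bridge on a fixed rescaled time interval, and suppose that its rescaled endpoints converge. The proportions of its two kinds of steps tend to $\xi$ and $\eta$. By the invariance principle for sampling without replacement \cite[Theorem~24.1]{Bil68}, the rescaled bridge converges to a Brownian bridge. The variance per unit time is indeed $4\xi\eta\beta/(2\gamma)^2=2$.

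\begin{lemma}\label{notouch}
For all $k$ and $t$, we have $X_k(t)>X_{k+1}(t)$ almost surely.
\end{lemma}

\begin{proof}
Let $K>0$ and $0<h\le1$, and take chords over $[t-h,t+h]$. Let $\cF_h$ be generated by all values of $X$ except those of $X_1,\ldots,X_k$ on $(t-h,t+h)$. We claim that there is a $\pi_K>0$, independent of $h$, such that
\begin{equation}\label{push}
\PP\bigl(X_k(t)\ge\overline{X_k}(t)+K\sqrt h\bigm|\cF_h\bigr)\ge\pi_K\quad\text{almost surely}.
\end{equation}

For finite $n$, we resample the first $k$ curves on the largest grid interval inside $[t-h,t+h]$. We remove the floor and lower the endpoints of the $i$-th curve to those of $X_k^n-i\sqrt h$, rounded to admissible values. By Lemma~\ref{gibbs}, the conditional probability of the event in \eqref{push} is at least the probability that independent bridges with these endpoints are disjoint and that the lowest one satisfies the required inequality.

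Let $\pi_K>0$ be the corresponding probability for Brownian bridges, with $K+1$ in place of $K$. By affine invariance and Brownian scaling, it depends neither on the endpoints nor on $h$. By the invariance principle, the conditional probability is at least $\pi_K-o(1)$, uniformly for bounded endpoints. We multiply this inequality by a non-negative bounded continuous function of the data that generate $\cF_h$, take expectations, and let $n\to\infty$. Since the event is closed, \eqref{push} follows.

The event $\mathcal H_h=\{X_{k+1}(t)<\overline{X_{k+1}}(t)+K\sqrt h\}$ lies in $\cF_h$. Given $\epsilon>0$, Lemma~\ref{tight} allows us to choose $K$ such that $\PP(\mathcal H_h)\ge1-\epsilon$ for all $h$. Since $\overline{X_{k+1}}\le\overline{X_k}$, \eqref{push} gives
$$\PP\bigl(X_k(t)>X_{k+1}(t)\bigm|\cF_h\bigr)\ge\pi_K\quad\text{on }\mathcal H_h .$$
As $h\downarrow0$, the $\sigma$-algebras $\cF_h$ increase, and by continuity they generate all of $X$. So the left-hand side converges almost surely to the indicator of $\{X_k(t)>X_{k+1}(t)\}$. This event therefore has probability at least $1-\epsilon$.
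\end{proof}

A sequence of random continuous curves $X_1>X_2>\cdots$ on $\mathbb R$ has the \emph{Brownian Gibbs property} if the following holds for all $k$ and $a<b$. Given all values except those of $X_1,\ldots,X_k$ on $(a,b)$, these $k$ curves are independent Brownian bridges on $[a,b]$, conditioned on $X_1>\cdots>X_k>X_{k+1}$. By further conditioning, the analogous statement then holds for any block of consecutive curves.

\begin{prop}\label{BG}
The limit $X$ has the Brownian Gibbs property.
\end{prop}

\begin{proof}
Fix $k$ and $a<b$. By Skorokhod's theorem, we may assume that $X^n\to X$ almost surely along the subsequence. By Lemma~\ref{notouch}, the values of $X_1,\ldots,X_{k+1}$ are almost surely strictly ordered at $a$ and at $b$.

Fix such a realization, and consider $k$ independent Brownian bridges with these endpoints, together with the continuous floor $X_{k+1}$. They are strictly ordered with positive probability. They are weakly but not strictly ordered with probability zero, since a Brownian bridge that starts and ends above a continuous function almost surely does not touch it without crossing it (see \cite[Section~2]{CH14}).

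The relation $\succ$ lies between strict and weak ordering. So the invariance principle shows that the conditioned bridges of Lemma~\ref{gibbs}(a), taken on the largest grid interval inside $[a,b]$, converge weakly to the conditioned Brownian bridges. We test Lemma~\ref{gibbs}(a) against the product of a bounded continuous function of the resampled curves and a bounded continuous function of the remaining data, and pass to the limit by dominated convergence. This gives the required conditional law. In particular, the curves $X_k$ are strictly ordered everywhere.
\end{proof}

We quote the main theorem of \cite{AH23}, with the curves multiplied by $\sqrt2$ to match our normalization.

\begin{theorem}[Aggarwal and Huang]\label{AH}
Let $X$ have the Brownian Gibbs property. Suppose that for each $\epsilon>0$, there is a $K$ such that
$$\PP\bigl(|X_1(t)+t^2|\le\epsilon t^2+K\bigr)\ge1-\epsilon\quad\text{for all }t\in\mathbb R.$$
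Then $X$ has the law of $(\cA_k(t)-t^2+\mathfrak lt+\mathfrak c)_{k\ge1}$, where $(\mathfrak l,\mathfrak c)$ is a pair of real random variables independent of the Airy line ensemble $\cA$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main1}]
By \eqref{onept}, $X_1(t)+t^2$ has distribution function $F_2$ for every $t$. Together with Proposition~\ref{BG}, this verifies the hypotheses of Theorem~\ref{AH}. It follows that $\cA_1(t)+\mathfrak lt+\mathfrak c$ has the same law as $\cA_1(t)$. By independence, the characteristic function of $\mathfrak lt+\mathfrak c$ equals $1$ near the origin, so $\mathfrak lt+\mathfrak c=0$ almost surely. The choices $t=0$ and $t=1$ give $\mathfrak l=\mathfrak c=0$.

Thus every subsequential limit has the law of $(\cA_k(t)-t^2)_{k\ge1}$. By Lemma~\ref{tight}, the whole sequence converges.
\end{proof}

\begin{thebibliography}{DFF+21}

\bibitem[Agg20]{Agg20} A.~Aggarwal, Arctic boundaries of the ice model on three-bundle domains, \emph{Invent. Math.} 220 (2020).

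\bibitem[ACH24]{ACH24} A.~Aggarwal, I.~Corwin and M.~Hegde, Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341.

\bibitem[AH23]{AH23} A.~Aggarwal and J.~Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.

\bibitem[AD78]{AD78} R.~Ahlswede and D.~E.~Daykin, An inequality for the weights of two families of sets, their unions and intersections, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

\bibitem[And79]{And79} G.~E.~Andrews, Plane partitions (III): the weak Macdonald conjecture, \emph{Invent. Math.} 53 (1979).

\bibitem[ACJ23]{ACJ23} A.~Ayyer, S.~Chhita and K.~Johansson, GOE fluctuations for the maximum of the top path in alternating sign matrices, \emph{Duke Math. J.} 172 (2023).

\bibitem[BDZ13]{BDZ13} R.~E.~Behrend, P.~Di~Francesco and P.~Zinn-Justin, A doubly-refined enumeration of alternating sign matrices and descending plane partitions, \emph{J. Combin. Theory Ser. A} 120 (2013).

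\bibitem[Bil68]{Bil68} P.~Billingsley, \emph{Convergence of Probability Measures}, Wiley, 1968.

\bibitem[BO26]{BO26} A.~Bufetov and E.~Obukhov, The limit shape of uniform alternating sign matrices, arXiv:2612.02173; see also arXiv:2609.16994.

\bibitem[CP08]{CP08} F.~Colomo and A.~G.~Pronko, Emptiness formation probability in the domain-wall six-vertex model, \emph{Nuclear Phys. B} 798 (2008).

\bibitem[CP10]{CP10} F.~Colomo and A.~G.~Pronko, The limit shape of large alternating sign matrices, \emph{SIAM J. Discrete Math.} 24 (2010).

\bibitem[CP24]{CP24} F.~Colomo and A.~G.~Pronko, Evaluation of integrals for the emptiness formation probability in the square-ice model, \emph{Nuclear Phys. B} 1004 (2024), 116565.

\bibitem[CH14]{CH14} I.~Corwin and A.~Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).

\bibitem[CH16]{CH16} I.~Corwin and A.~Hammond, KPZ line ensemble, \emph{Probab. Theory Related Fields} 166 (2016).

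\bibitem[DFF+21]{DFF21} E.~Dimitrov, X.~Fang, L.~Fesser, C.~Serio, C.~Teitler, A.~Wang and W.~Zhu, Tightness of Bernoulli Gibbsian line ensembles, \emph{Electron. J. Probab.} 26 (2021).

\bibitem[FK19]{FK} I.~Fischer and M.~Konvalinka, A bijective proof of the ASM theorem, Part II: ASM enumeration and ASM-DPP relation, arXiv:1912.01354.

\bibitem[FR26]{FR26} I.~Fischer and M.~Reibnegger, A new antisymmetrizer-to-determinant formula and a conjecture of Colomo and Pronko, arXiv:2608.24548.

\bibitem[FSA21]{FSA} I.~Fischer and F.~Schreier-Aigner, The relation between alternating sign matrices and descending plane partitions: $n+3$ pairs of equivalent statistics, arXiv:2106.11568.

\bibitem[Gor14]{Gor14} V.~Gorin, From alternating sign matrices to the Gaussian unitary ensemble, \emph{Comm. Math. Phys.} 332 (2014).

\bibitem[Joh05]{Joh05} K.~Johansson, The arctic circle boundary and the Airy process, \emph{Ann. Probab.} 33 (2005).

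\bibitem[Kup96]{Kup96} G.~Kuperberg, Another proof of the alternating-sign matrix conjecture, \emph{Internat. Math. Res. Notices} (1996).

\bibitem[Li26]{Li26} Y.~Li, The Colomo--Pronko conjecture for frozen-corner alternating sign matrices, arXiv:2609.14351.

\bibitem[Oka98]{Oka98} S.~Okada, Applications of minor summation formulas to rectangular-shaped representations of classical groups, \emph{J. Algebra} 205 (1998).

\bibitem[PS02]{PS02} M.~Pr\"ahofer and H.~Spohn, Scale invariance of the PNG droplet and the Airy process, \emph{J. Stat. Phys.} 108 (2002).

\bibitem[PS24]{PS24} M.~Pr\"ahofer and H.~Spohn, Domain wall fluctuations of the six-vertex model at the ice point, \emph{J. Phys. A} 57 (2024).

\bibitem[Ser74]{Ser74} R.~J.~Serfling, Probability inequalities for the sum in sampling without replacement, \emph{Ann. Statist.} 2 (1974).

\bibitem[Str06]{Str06} Yu.~G.~Stroganov, Izergin--Korepin determinant at a third root of unity, \emph{Theoret. and Math. Phys.} 146 (2006).

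\bibitem[TW08]{TW08} C.~A.~Tracy and H.~Widom, Integral formulas for the asymmetric simple exclusion process, \emph{Comm. Math. Phys.} 279 (2008).

\bibitem[Zei96a]{Zei96a} D.~Zeilberger, Proof of the alternating sign matrix conjecture, \emph{Electron. J. Combin.} 3 (1996).

\bibitem[Zei96b]{Zei96b} D.~Zeilberger, Proof of the refined alternating sign matrix conjecture, \emph{New York J. Math.} 2 (1996).

\end{thebibliography}

\end{document}
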